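\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\CPbar}{\overline{\mathbb{C}P^2}}

\begin{document}

\title{On folds, corks and orientable surfaces in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{4-manifolds, fold, exotic surface, cork, branched covering}

\begin{abstract}
We show that every closed, simply connected 4-manifold, in particular the 4-sphere, contains infinitely many closed \emph{orientable} surfaces which are topologically isotopic but pairwise smoothly inequivalent. The surfaces have several components. The construction inserts a fold circle into a symplectic 4-manifold. Next to the fold, fiber sums turn into sum stabilizations, which makes the manifold standard. A double branched covering removes the fold again and restores the Seiberg--Witten invariants.
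\end{abstract}
\maketitle

\section{Introduction}

Two smooth surfaces in a 4-manifold form an \emph{exotic pair} if they are topologically ambiently isotopic although no diffeomorphism of the 4-manifold takes one to the other. Since Finashin, Kreck and Viro~\cite{FKV} detected such pairs in~$S^4$ by means of double branched coverings, many more have been found, including Miyazawa's projective planes~\cite{Miyazawa}. All closed examples in~$S^4$ that we are aware of are non-orientable. Orientable examples exist in the 4-ball if the surfaces are allowed to have boundary~\cite{JMZ,Hayden}, and these include links~\cite{HKKMPS}. Closed orientable examples have been obtained from rim surgery and its variants~\cite{FS97,Finashin,KR} and from exotic structures on auxiliary manifolds~\cite{HS,BBMT}, but under hypotheses on the ambient manifold which exclude~$S^4$. It is a long-standing question whether~$S^4$ contains an exotic pair of closed orientable surfaces. To our knowledge no example has been found, connected or not.

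One step in our approach to this question has a parallel in the work of Behrens~\cite{Behrens} on simple wrinkled fibrations. He shows that substitutions made next to a fold have a very simple effect on the total space. They perform surgery on a curve that is geometrically dual to the fold vanishing cycle, and if that curve is null-homotopic, they split off an $S^2$-bundle over~$S^2$ (\cite[Lemmas~5.1 and~5.3]{Behrens}, see also~\cite{Hayano}). For torus fibers this forces the total space to be a standard connected sum~\cite[Theorem~1.1]{Behrens}. We use a similar effect to turn a symplectic manifold into a standard one, and then undo it in a branched covering. The outcome is the following.

\begin{theorem}\label{T:main}
Let $X$ be a smooth, closed, simply connected 4-manifold, for example~$S^4$. Then~$X$ contains an infinite family of smoothly embedded, closed, orientable surfaces which are topologically ambiently isotopic, and no two of which are related by a diffeomorphism of~$X$.
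\end{theorem}

Nothing is assumed about the smooth structure or the gauge theoretic invariants of~$X$. We stress that our surfaces are \emph{disconnected}: they have at most three components of positive genus and a number of spherical ones. We do not settle the question for connected surfaces in~$S^4$.

\smallskip
Here is a plan of the paper. Section~\ref{S:prelim} collects the results that we quote. The most important one is Gompf's infinite order cork~\cite{Gompf17}. Our surfaces arise by twisting this cork in the complement of one fixed surface, a method which goes back to Akbulut~\cite{Akbulut} and is also used in~\cite{Hayden}. The difficulty is to find an orientable surface whose complement notices the twist.

In Section~\ref{S:folds} we study substitutions next to a fold and construct two successive double branched coverings $W\to X_1\to X$ such that~$W$ is symplectic and the lifted cork twists change its Seiberg--Witten invariants. The branch set of the composition is orientable but singular. In Section~\ref{S:merging} we show that its singular points occur in mirror pairs and can be merged, at a cost which the invariants do not see. This step is inspired by the removal of double points in~\cite{IP}. Symplectic branched coverings of simply connected 4-manifolds were constructed before in~\cite{ABCKLZ}, but we need an embedded, orientable branch set and control over the cork. The proof is completed in Section~\ref{S:proof}, and Section~\ref{S:concluding} lists some remaining problems.

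\subsection*{Conventions}
Manifolds are smooth, compact and oriented. Diffeomorphisms and codimension zero embeddings preserve orientations unless we say otherwise, but Theorem~\ref{T:main} also rules out orientation reversing diffeomorphisms. We write~$nY$ for the connected sum of~$n$ copies of~$Y$ and~$\nu S$ for an open tubular neighborhood of~$S$.

\section{Preliminaries}\label{S:prelim}

\subsection{Circles, stabilizations and coverings}\label{S:circles}
We use the following standard facts about circles in 4-manifolds (see~\cite[Section~5.2]{GS}). Homotopic collections of disjoint circles are isotopic. Surgery on a null-homotopic circle adds an $S^2$-bundle over~$S^2$ as a connected summand, and in a simply connected non-spin manifold the two bundles give the same result, relative to the boundary. Surgery on $S^1\times\pt\subset S^1\times S^3$ gives~$S^4$ for either framing. Finally, counting Euler characteristics shows that surgery on circles which are linearly independent in rational homology does not change~$b_2$ of a closed manifold.

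\begin{theorem}[Wall~\cite{Wall}, Kreck~{\cite[Theorem~2]{Kreck}}]\label{T:stable}
Let $Y$ and $Y'$ be simply connected 4-manifolds of equal signature which are both spin or both non-spin, and whose boundaries are (possibly empty) unions of homology spheres. Then any diffeomorphism $\del Y\to\del Y'$ extends to a diffeomorphism
\[
Y\#u(S^2\times S^2)\longrightarrow Y'\#v(S^2\times S^2)
\]
for some $u,v\geq0$.
\end{theorem}

Kreck's hypothesis is that $Y\cup\overline{Y'}$ is null-bordant, as a spin or an oriented manifold respectively. This holds because its signature vanishes.

A \emph{branched covering} along an embedded surface $F\subset X$ is a map which is a finite covering over~$X\setminus F$ and is modeled on $(z,w)\mapsto(z^l,w)$, $l\geq1$, at the points over~$F$. Every action of~$\pi_1(X\setminus F)$ on a finite set defines such a covering and determines its total space up to diffeomorphism. In particular, a pair~$(X,F)$ has only finitely many branched coverings of a given degree.

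\subsection{Seiberg--Witten invariants}\label{S:SW}
For a closed 4-manifold~$W$ with $b_1=0$ and $b^+>1$ let $\|W\|$ be the largest absolute value of its Seiberg--Witten invariants. This is a finite number and a diffeomorphism invariant. We need three results.
\begin{enumerate}
\item[(S1)] If $W$ is symplectic, then $\|W\|\neq0$ \cite{Taubes}.
\item[(S2)] Let $T\subset W$ be the regular fiber of a cusp neighborhood, and assume that $W$ and $W\setminus T$ are simply connected. Then knot surgery along~$T$ with a knot~$K$ multiplies the Seiberg--Witten polynomial $\SW_W\in\Z[H_2(W)]$ by $\Delta_K(t)$, where~$\Delta_K$ is the symmetrized Alexander polynomial and $t=\exp(2[T])$ \cite{FS98}.
\item[(S3)] If $R$ is a rational homology 4-sphere, then $\|W\#R\|=\|W\|$ (see~\cite{KMT}).
\end{enumerate}

\begin{lemma}\label{T:harmless}
Let $W$ and $W'$ be closed and simply connected with $b^+>1$, and let $R$ and $R'$ be closed and connected with $b_2=0$. If $W\#R\cong W'\#R'$, then $\|W\|=\|W'\|$.
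\end{lemma}
\begin{proof}
Choose framed circles in $W\#R$ which form a basis of the first rational homology. Since $W$ is simply connected they can be isotoped into the summand~$R$. Likewise, their images can be isotoped into~$R'$. Surgery on them gives a diffeomorphism $W\#R_1\cong W'\#R_1'$, where $R_1$ and $R_1'$ are rational homology spheres. Now apply~(S3).
\end{proof}

\subsection{An infinite order cork}\label{S:cork}
Let $C$ be a 4-manifold and $f$ a diffeomorphism of~$\del C$. If~$Y$ contains a specified collection of disjoint copies of~$C$, we denote by~$Y[k]$ the result of cutting out all of them and gluing them back by~$f^k$. Let~$T$ be a regular fiber of the elliptic surface~$E(2)$ and put $E^\circ=E(2)\setminus\nu T$.

\begin{proposition}[Gompf, Naylor--Schwartz]\label{T:cork}
There are a contractible 4-manifold~$C$, a diffeomorphism~$f$ of~$\del C$ and an embedding of~$C$ into the interior of~$E^\circ$ with the following properties.
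\begin{enumerate}
\item $C\cup_{f^k}\overline{C}\cong S^4$ for all $k\in\Z$.
\item Relative to its boundary, $E^\circ[k]$ is obtained from $E^\circ$ by knot surgery along a regular fiber with a twist knot~$K_k$. For $k\neq0$ the polynomial $\Delta_{K_k}$ has leading coefficient~$\pm k$.
\item $E^\circ\setminus C$ is simply connected.
\end{enumerate}
\end{proposition}
\begin{proof}
We take the cork $C(1,1;-1)$ of~\cite{Gompf17} and recall enough of its construction to verify~(3). Write a neighborhood of a regular fiber of~$E(2)$ as $S^1\times M$, where~$M$ is the exterior of an unknot, so that the 24 vanishing cycles are alternately parallel to $S^1\times\pt$ and to the meridian of the unknot. The twist knots arise from the unknot by $\pm1/k$-surgery on the boundary of a punctured torus $\Sigma\subset M$. Gompf starts with $[-1,1]\times S^1\times\Sigma$ and lets~$f$ be the Dehn twist of the annulus $[-1,1]\times\del\Sigma$ times the identity of~$S^1$, so that regluing by~$f^k$ is the knot surgery with~$K_k$. Using two vanishing disks he converts this submanifold into $[-1,1]\times P$, where~$P$ is the exterior of the figure eight knot, with meridian $\mu=S^1\times\pt$. He then obtains~$C$ by attaching a 2-handle along~$\mu$ with framing~$\pm1$. Its core consists of an annulus $S^1\times(\text{arc})$ in $S^1\times M$ and a third vanishing disk. Outside $S^1\times M$ the cork therefore lies over thin neighborhoods of three vanishing paths. Choosing~$T$ away from these gives~(2).

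The twisted doubles in~(1) are Gluck twists on roll spins of the figure eight knot. Since this knot has unknotting number one, they are standard by~\cite{NS}.

For~(3), note that $\del C$ is the union of two copies of~$P$, glued by a map that preserves~$\mu$. Hence~$\mu$ normally generates~$\pi_1(\del C)$. Remove from the base of~$E^\circ$ the image of $S^1\times M$ and the neighborhoods of the three paths, and call the remaining connected region~$\Omega$. A parallel copy of the annulus above moves~$\mu$, in the complement of~$C$, into a regular fiber over~$\Omega$. Two of the 21 unused vanishing cycles are consecutive, and their vanishing disks kill the fundamental group of the fiber over~$\Omega$. So $\pi_1(\del C)$ maps trivially to~$\pi_1(E^\circ\setminus\operatorname{int} C)$. By van Kampen's theorem the latter group equals $\pi_1(E^\circ)$, which is trivial.
\end{proof}

We fix $(C,f)$ from now on. Deleting a small ball from~$\overline{C}$ in $S^4=C\cup\overline{C}$ gives an embedding $C\subset B^4$ with simply connected complement. By~(1) we have
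\begin{equation}\label{E:ball}
B^4[k]\cong B^4\quad\text{relative to the boundary.}
\end{equation}
A copy of~$C$ in a 4-manifold is called \emph{standard} if it lies in an embedded 4-ball in this way.

\section{Folds and substitutions}\label{S:folds}

In the torus $T^2=S^1\times S^1$ we consider the geometrically dual curves $a=S^1\times\pt$ and $b=\pt\times S^1$. We fix a spin structure on~$T^2$ which extends over the solid torus $D^2\times S^1$.

\begin{definition}\label{D:block}
A \emph{block} is a closed symplectic 4-manifold~$Z$ together with a symplectic torus with simply connected complement and an identification of a closed tubular neighborhood of this torus with $T^2\times D^2$. We write~$Z^\circ$ for the complement of the interior of the neighborhood. The block is \emph{spin} if~$Z$ has a spin structure which restricts to the fixed one on $T^2\times D^2$.
\end{definition}

Changes of the normal framing act transitively on the spin structures of~$T^2$. So if~$Z$ is spin, we can and will choose the framing to make the block spin. We use three kinds of blocks: the spin block~$E(2)$ of signature~$-16$, its blow-ups $E(2)\#j\CPbar$, and a spin block~$Z_+$ of positive signature~$16s$. The existence of~$Z_+$ is due to Park~\cite[Section~3]{Park}.

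Let $\ZZ=(Z_1,\dots,Z_r)$ be a nonempty sequence of blocks, and let~$M(\ZZ)$ be the fiber sum of $T^2\times S^2$ with $Z_1,\dots,Z_r$ along $r$ fibers $T^2\times\pt$. By~\cite{Gompf95} it is symplectic, and a further fiber~$T_0$ is a symplectic torus. We put
\[
N(\ZZ)=M(\ZZ)\setminus\nu T_0,\qquad \del N(\ZZ)=T^2\times S^1 .
\]
This is the union of the~$Z_i^\circ$ with the product of~$T^2$ and a planar surface. The fundamental group of that product is generated by~$a$, $b$ and any~$r$ of the $r+1$ boundary circles of the planar surface. Hence $N(\ZZ)$ is simply connected.

\begin{definition}\label{D:folded}
The \emph{folded sum} of~$\ZZ$ is the closed manifold
\[
\Phi(\ZZ)=N(\ZZ)\cup Q,\qquad Q=(D^2\times S^1)\times S^1,
\]
where $\del Q$ is identified with $T^2\times S^1$ in the obvious way, so that~$a$ bounds a disk in~$Q$.
\end{definition}

To explain the name, take a Morse function on the solid torus which builds it from its boundary with one 2-handle and one 3-handle, and multiply it with the identity of~$S^1$. This extends the torus fibration of~$\del N(\ZZ)$ over~$Q$, with one circle of indefinite folds, whose vanishing cycle is~$a$, followed by one circle of definite folds (compare~\cite[Section~3]{Behrens}).

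The manifold $\Phi(\ZZ)$ is simply connected, and its signature is $\sum\sigma(Z_i)$ by Novikov additivity. It is spin if all blocks are spin, by our choice of spin structure on~$T^2$. It is not spin if one of the blocks is a blow-up, performed away from the torus.

\subsection{Substituting a block}
We first determine what happens when a further block~$Z$ is inserted next to the fold.

\begin{lemma}[Sum stabilizations]\label{T:substitution}
Let $K$ be a compact codimension zero submanifold of the interior of~$N(\ZZ)$ with simply connected complement. Then there is a diffeomorphism
\[
\Phi(\ZZ,Z)\cong\Phi(\ZZ)\#\Phi(Z)\#S
\]
which is the identity on~$K$, where~$S$ is an $S^2$-bundle over~$S^2$. If $\Phi(\ZZ,Z)$ is spin, or if $\Phi(\ZZ)$ is not spin, then we can take $S=S^2\times S^2$.
\end{lemma}
\begin{proof}
The manifold $\Phi(\ZZ,Z)$ is obtained by gluing $N(\ZZ)$, $Z^\circ$ and~$Q$ to the three boundary components of $T^2\times\Pi$, where~$\Pi$ is a pair of pants. Splitting off the circle factor~$b$ we can write
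\[
(T^2\times\Pi)\cup Q=Y\times b,\qquad Y=(a\times\Pi)\cup(D^2\times S^1),
\]
where the solid torus is attached over one boundary circle~$\del_0$ of~$\Pi$, with meridian~$a$. Choose an arc in~$\Pi$ with both ends on~$\del_0$ which separates the other two boundary circles. The annulus $a\times(\text{arc})$ and two meridian disks form a 2-sphere. It exhibits~$Y$ as the connected sum of two solid tori, both with meridian~$a$. Consequently, $\Phi(\ZZ,Z)$ is obtained from $\Phi(\ZZ)$ and~$\Phi(Z)$ by removing a neighborhood $B^3\times b$ of the dual curve from each of them and identifying the two boundaries.

Since $\Phi(\ZZ)\setminus K$ is simply connected, $b$ is isotopic in it to a small unknotted circle. So the complement of $B^3\times b$ in~$\Phi(\ZZ)$ is $\Phi(\ZZ)\#(S^2\times D^2)$, relative to~$K$. Gluing $S^2\times D^2$ to the complement of $B^3\times b$ in~$\Phi(Z)$ is surgery on~$b$ with one of the two framings. As~$b$ is null-homotopic in~$\Phi(Z)$, the result is $\Phi(Z)\#S$. The last statement is clear in the spin case and follows from Section~\ref{S:circles} otherwise.
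\end{proof}

\begin{remark}
As in the substitution $(a\,|\,a,b,a)$ of~\cite[Lemma~5.3]{Behrens}, the summand~$S$ is produced by surgery on the curve dual to the vanishing cycle. In other language, $\Phi(\ZZ)$ is a logarithmic transform of multiplicity zero, and splittings of this kind go back to Gompf's work on elliptic surfaces~\cite{Gompf91}.
\end{remark}

\subsection{Removing the fold}
Let $B=\{x,y\}\times S^1\times S^1\subset Q$, where $x,y$ are two interior points of~$D^2$. We give these parallel tori opposite orientations. Then~$B$ is null-homologous and has trivial normal bundle.

\begin{lemma}\label{T:unfolding}
There is a double covering $q\colon W\to\Phi(\ZZ)$ branched along~$B$ which is trivial over~$N(\ZZ)$, and whose total space is simply connected and symplectic.
\end{lemma}
\begin{proof}
The double covering of~$D^2$ branched at $x$ and~$y$ is an annulus, and it is trivial over~$\del D^2$. Multiply it with $S^1\times S^1$ and extend it trivially over~$N(\ZZ)$. The total space consists of two copies of~$N(\ZZ)$ glued along $T^2\times S^1$ by
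\[
(\alpha,\beta,\theta)\mapsto(-\alpha,\beta,\theta).
\]
In particular, it is simply connected. Let $\omega$ be the symplectic form of~$M(\ZZ)$. The form~$-\omega$ induces the same orientation on~$M(\ZZ)$ but the opposite orientations on~$T_0$ and on its normal bundle. So the gluing map comes from an orientation preserving map of symplectic tori, covered by a map of normal bundles that reverses the orientation of the fibers. Thus~$W$ is a symplectic sum of $(M(\ZZ),\omega)$ and $(M(\ZZ),-\omega)$ in the sense of~\cite{Gompf95}.
\end{proof}

\subsection{A tower of double coverings}
For the rest of the paper let~$X$ be closed and simply connected, and fix a standard copy $C\subset X$.

\begin{proposition}\label{T:tower}
There are double branched coverings
\[
W\xrightarrow{\ q\ }X_1\xrightarrow{\ p\ }X
\]
with the following properties.
\begin{enumerate}
\item $p$ is branched along a connected, oriented surface $U\subset X\setminus C$.
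\item $q$ is branched along a pair of oriented tori $B\subset X_1\setminus p^{-1}(C)$ with trivial normal bundles and $[B]=0$.
\item Let $W[k]$ be obtained by twisting the four lifts of~$C$. Then $W[k]$ is simply connected, $b^+(W[k])>1$, and $\|W[k]\|\geq k^2$ for all $k\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1: The stable class.}
We choose a sequence~$\ZZ_0$ of blocks with $Z_1=E(2)$ and total signature~$2\sigma(X)$ as follows. If~$X$ is spin, then $16$ divides~$\sigma(X)$ and we use copies of $Z_+$ and~$E(2)$. Otherwise we use enough copies of~$Z_+$ and one block $E(2)\#j\CPbar$ with $j\geq1$. Then $\Phi(\ZZ_0)$ is spin if and only if~$X$ is.

Let $K\subset Z_1^\circ=E^\circ$ be the union of the copy~$C_1$ of~$C$ from Proposition~\ref{T:cork} and a standard copy~$C_2$ in a ball disjoint from~$C_1$. The complement of~$K$ in~$E^\circ$ is simply connected. Hence so is its complement in~$N(\ZZ)$ for every sequence~$\ZZ$ starting with~$Z_1$. The complement of the two standard copies of~$C$ in $X\#X$ is simply connected as well. We apply Theorem~\ref{T:stable} to these complements and glue the corks back in. This gives a diffeomorphism
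\begin{equation}\label{E:stable}
\Phi(\ZZ_0)\#u(S^2\times S^2)\cong X\#X\#v(S^2\times S^2)
\end{equation}
which identifies $C_1$ and~$C_2$, as parametrized submanifolds, with the copies of~$C$ in the two summands~$X$.

\smallskip
\textit{Step 2: Producing the stabilizations.}
Let $\ZZ_n$ be obtained from~$\ZZ_0$ by appending $n$ copies of~$Z_+$ and $ns$ copies of~$E(2)$. The manifold $A=\Phi(Z_+)\#s\,\Phi(E(2))$ is simply connected and spin, and has signature zero. By Lemma~\ref{T:substitution},
\[
\Phi(\ZZ_n)\cong\Phi(\ZZ_0)\#nA\#n(s+1)(S^2\times S^2)
\]
relative to~$K$. By Theorem~\ref{T:stable} there are $u'$ and $v'$ with $A\#u'(S^2\times S^2)\cong v'(S^2\times S^2)$, and $v'\geq u'$ by comparing~$b_2$. Fix $n\geq\max(u,u')$. Then we can dissolve the copies of~$A$ one after the other without ever decreasing the number of summands $S^2\times S^2$. Together with~\eqref{E:stable} we obtain, for some~$g$,
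\begin{equation}\label{E:standard}
\Phi(\ZZ_n)\cong X_1:=X\#X\#g(S^2\times S^2),
\end{equation}
again matching~$K$ with the two copies of~$C$.

Now $X_1$ is the double covering of~$X$ branched along an unknotted surface~$U$ of genus~$g$ in a ball disjoint from~$C$, and the two copies of~$C$ form the preimage of~$C$. This defines~$p$. We define~$q$ by Lemma~\ref{T:unfolding} and~\eqref{E:standard}. Since $K\subset N(\ZZ_n)$, properties (1) and~(2) hold.

\smallskip
\textit{Step 3: The invariants.}
The manifold~$W$ contains two copies of~$E^\circ$, so $b^+(W)>1$. As~$C$ is contractible, twisting changes neither the fundamental group nor the intersection form. By~\eqref{E:ball} the twists along the two lifts of~$C_2$ have no effect. By Proposition~\ref{T:cork}(2) the twists along the two lifts of~$C_1$ are knot surgeries with~$K_k$ along regular fibers $T_1$ and~$T_2$, one in each copy of~$E^\circ$.

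We check the hypotheses of~(S2). Each~$T_i$ lies in a cusp neighborhood. The group $\pi_1(E^\circ\setminus T_i)$ is generated by a loop in~$\del E^\circ$. The complement in~$W$ of one copy of~$E^\circ$ is simply connected, by the argument used for~$N(\ZZ)$, and this remains true after twisting in the other copy. So the complement of~$T_i$ is simply connected, both before and after the surgery along the other torus. In particular $[T_i]\neq0$. Therefore
\[
\SW_{W[k]}=\SW_W\cdot\Delta_{K_k}(t_1)\cdot\Delta_{K_k}(t_2),\qquad t_i=\exp(2[T_i]).
\]
Choose a translation invariant total order on the free abelian group~$H_2(W)$. Since $\SW_W\neq0$ by~(S1), the leading coefficient of the product is a nonzero multiple of~$k^2$. This proves~(3).
\end{proof}

\section{Merging singular points}\label{S:merging}

The composition $\pi=p\circ q\colon W\to X$ has degree four and is branched along the oriented surface $F_0=U\cup p(B)$. This surface is disjoint from~$C$ but need not be embedded. In this section we replace it by an embedded one.

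\subsection{Mirror pairs}
We consider two local models for maps of degree four to~$\C^2$, with coordinates $(u,w)$ on the target.
\begin{enumerate}
\item[(T)] The map $\C^2\to\C^2$, $(z,v)\mapsto(z^2,z+v^2)$. Its branch set is the \emph{tangency} $\{u(u-w^2)=0\}$.
\item[(D)] The map $\C^2\sqcup\C^2\to\C^2$ given by $(z,w)\mapsto(z^2,w)$ on the first copy and by $(u,v)\mapsto(u,v^2)$ on the second. Its branch set is the \emph{double point} $\{uw=0\}$.
\end{enumerate}
The scaling $(u,w)\mapsto(t^4u,t^2w)$, $t>0$, lifts in both models to a weighted scaling of the source. It follows that the ball $\{|u|^2+|w|^4\leq\varepsilon\}$ is covered by one ball in~(T) and by two balls in~(D), and that the models are products near the boundary.

A point of~$F_0$ at which~$\pi$ has one of these forms is \emph{positive} if the chart on~$X$ can be chosen to preserve the orientations of~$X$ and of both branches of~$F_0$. It is \emph{negative} if the chart can be chosen to reverse all three. A positive and a negative point of the same type form a \emph{mirror pair}.

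\begin{lemma}\label{T:mirror}
After an isotopy of~$B$ in $X_1\setminus p^{-1}(C)$, the surface~$F_0$ is embedded except at finitely many points, and these can be grouped into mirror pairs.
\end{lemma}
\begin{proof}
Make $B$ transverse to $\widetilde U=p^{-1}(U)$. Near a point of $B\cap\widetilde U$ choose coordinates $(z,w)$ in which $p(z,w)=(z^2,w)$. We let~$z$ induce the normal orientation of~$\widetilde U$. We let~$w$ induce the orientation of~$\widetilde U$ if the intersection point is positive, and the opposite one if it is negative. Locally $B$ is a graph over the $z$-plane. So we can isotope it to agree with $\{w=z\}$ near the point, without creating further intersections. Then~$W$ has local coordinates $(z,v)$ with $v^2=w-z$, and~$\pi$ is given by the model~(T). The sign of this tangency is the sign of the intersection point. Since $[B]=0$, there are as many positive tangencies as negative ones.

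Now $p|_B$ is an immersion, and it is injective near $B\cap\widetilde U$. Away from~$\widetilde U$ the map~$p$ is a local diffeomorphism. So a further small isotopy of~$B$ makes all double points of~$p|_B$ transverse. They lie outside~$U$, and there are no triple points because~$p$ has degree two. At each double point the two branches come from different sheets of~$p$. Hence~$\pi$ is given by the model~(D), with the usual sign.

It remains to count the double points. The differential of~$p$ maps the normal bundle of~$B$ to the normal bundle of the immersion~$p|_B$, and is an isomorphism outside $B\cap\widetilde U$. At a tangency the normal coordinates are $w-z$ and $w^2-u=(w-z)(w+z)$, so along~$B$ this map is multiplication by~$2z$. Its index is the sign of the tangency. Hence the two normal bundles have the same total Euler number~$e$, which is zero. If $n_\pm$ denote the numbers of positive and negative double points, then
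\[
0=[p(B)]^2=e+2(n_+-n_-),
\]
and so $n_+=n_-$.
\end{proof}

\subsection{An embedded branch set}
A mirror pair can be removed by attaching a 1-handle to the base. Getting rid of that handle again requires surgeries on circles in the covering, which could create summands $S^2\times S^2$ and destroy the invariants. We prevent this by adding spheres to the branch set.

\begin{proposition}\label{T:merging}
There is an embedded, closed, oriented surface $F\subset X\setminus C$ such that, for every~$k$, the pair $(X[k],F)$ has a branched covering of degree four with total space $W[k]\#R_k$, where $R_k$ is closed and connected and $b_2(R_k)=0$.
\end{proposition}
\begin{proof}
All modifications will take place outside~$C$ and its preimage.

\smallskip
\textit{Step 1: Attaching 1-handles.}
Let $(x_j,y_j)$, $j=1,\dots,m$, be the mirror pairs. Remove small model balls around all these points, and glue the boundary sphere around~$x_j$ to the one around~$y_j$ by means of the model charts. The gluing map reverses the orientations of the spheres and of the links in which they meet~$F_0$. We obtain an oriented manifold
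\[
X'\cong X\#m(S^1\times S^3)
\]
with non-separating 3-spheres $\Sigma_1,\dots,\Sigma_m$ and an embedded, closed, oriented surface $F'\subset X'$. The charts also identify the coverings over the glued spheres. This gives a covering $W'\to X'$ of degree four, branched along~$F'$. Its total space is obtained from~$W$ by removing balls and gluing their boundaries in pairs.

\smallskip
\textit{Step 2: Adding spheres.}
Choose disjoint circles $\ell_1,\dots,\ell_m$ in $X'\setminus(F'\cup C)$ such that~$\ell_j$ crosses~$\Sigma_j$ once and misses the other~$\Sigma_i$. Let $D_j$ and~$D_j'$ be small disjoint 4-balls centered on~$\ell_j$, each meeting it in a diameter. Let $S_j\subset D_j$ and $S_j'\subset D_j'$ be small normal 2-spheres of~$\ell_j$. They are unknotted in these balls. Put
\[
F''=F'\cup\bigcup_j\,(S_j\cup S_j').
\]
The group $\pi_1(X'\setminus F'')$ is the free product of $\pi_1(X'\setminus F')$ and a free group on meridians of the spheres, and $\ell_j$ picks up the meridians of $S_j$ and~$S_j'$ once each. We extend the monodromy of~$W'$ as follows. To~$S_j$ we assign a 4-cycle. To~$S_j'$ we assign the unique permutation which makes the monodromy along~$\ell_j$ trivial. Let $V'\to X'$ be the resulting covering branched along~$F''$.

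The $l$-fold cyclic covering of~$S^4$ branched along an unknotted sphere is~$S^4$. So~$V'$ is obtained from~$W'$ by removing the four balls over each~$D_j$ and~$D_j'$ and gluing in, for each cycle of length~$l$ in the monodromy, a copy of~$S^4$ with $l$ balls removed. Altogether there is an integer~$m'$ such that
\begin{equation}\label{E:free}
V'[k]\cong W[k]\#m'(S^1\times S^3)\qquad\text{for all $k$.}
\end{equation}

Each $\ell_j$ lifts to four disjoint circles~$\ell_{j,i}$, $i\in\Z/4$. We claim that these $4m$ circles are linearly independent in $H_1(V';\Q)$. Over~$\del D_j$ there are four 3-spheres~$\Sigma_{j,i}$. Since the monodromy of~$S_j$ is a 4-cycle, we can number them so that~$\ell_{j,i}$ enters the preimage of~$D_j$ through~$\Sigma_{j,i}$ and leaves it through~$\Sigma_{j,i+1}$. Suppose that
\[
\sum_{j,i}c_{j,i}\,[\ell_{j,i}]=0 .
\]
Intersecting with~$\Sigma_{j,i}$ gives $c_{j,i}=c_{j,i-1}$, so that $c_{j,i}=c_j$ does not depend on~$i$. Projecting to~$X'$ and intersecting with~$\Sigma_j$ gives $4c_j=0$. This proves the claim. The same argument applies in~$V'[k]$.

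\smallskip
\textit{Step 3: Cancelling the 1-handles.}
Perform surgery on $\ell_1,\dots,\ell_m$ with arbitrary framings, inside neighborhoods disjoint from~$F''$. Since $X\setminus C$ is simply connected, the~$\ell_j$ are homotopic, and hence isotopic, in $X'\setminus C$ to the circles $S^1\times\pt$ in the $m$ summands $S^1\times S^3$. Thus the surgered manifold is diffeomorphic to~$X$ by a map which is the identity on~$C$. Let $F\subset X\setminus C$ be the image of~$F''$.

The covering $V'\to X'$ is trivial over the neighborhoods of the~$\ell_j$. So surgery on the lifts~$\ell_{j,i}$, with the lifted framings, gives a covering $V\to X$ branched along~$F$. It is trivial over~$C$, and therefore $V[k]$ is a covering of~$X[k]$ branched along~$F$.

Finally, $V[k]$ is obtained from the manifold~\eqref{E:free} by surgery on the~$\ell_{j,i}$. As $W[k]$ is simply connected, these circles can be isotoped into the summand $m'(S^1\times S^3)$, where they are still linearly independent. Hence $V[k]\cong W[k]\#R_k$ with $b_2(R_k)=b_2\big(m'(S^1\times S^3)\big)=0$.
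\end{proof}

Note that $F'$ has at most three components, coming from~$U$ and the two tori of~$B$. All other components of~$F$ are spheres.

\section{Exotic orientable surfaces}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $F\subset X\setminus C$ be the surface of Proposition~\ref{T:merging}, and let $D\subset X$ be a ball in which~$C$ lies in the standard way. By~\eqref{E:ball} there are diffeomorphisms $g_k\colon X[k]\to X$ which are the identity outside~$D$. We put
\[
F_k=g_k(F)\subset X,\qquad k\geq1 .
\]
These are smoothly embedded, closed, orientable surfaces.

Since $C$ is contractible, $f^k$ extends to a homeomorphism of~$C$ by Freedman's theorem~\cite{Freedman}. This gives a homeomorphism $h_k\colon X\to X[k]$ which is the identity outside~$C$. The homeomorphism $g_k\circ h_k$ of~$X$ takes $F$ to~$F_k$ and is supported in the ball~$D$. By the Alexander trick it is isotopic to the identity. So all~$F_k$ are topologically ambiently isotopic.

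Suppose that the pairs $(X,F_k)$ fell into finitely many classes under diffeomorphisms of either orientation behavior. Each pair has finitely many branched coverings of degree four, and each of those that is connected has two orientations. So the manifolds $W[k]\#R_k$ would represent only finitely many oriented diffeomorphism types. By Lemma~\ref{T:harmless} the sequence $\|W[k]\|$ would then be bounded, which contradicts Proposition~\ref{T:tower}(3). Hence there are infinitely many classes, and we choose one~$F_k$ from each.
\end{proof}

\section{Concluding remarks}\label{S:concluding}

\subsection{Connected surfaces}
The spheres added in Section~\ref{S:merging} have an essential role. They create the first homology which keeps the final surgeries from producing second homology. Joining them to the other components by tubes would impose new relations on the fundamental group of the complement, and our argument does not survive this. So the following remains open.

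\begin{problem}
Is there an exotic pair of connected, closed, orientable surfaces in~$S^4$?
\end{problem}

In particular, Theorem~\ref{T:main} says nothing about whether a topologically unknotted orientable surface is smoothly unknotted.

\subsection{Explicit examples}
The genera and the number of components of our surfaces depend on the stabilizations in Theorem~\ref{T:stable} and on the position of~$B$ after the diffeomorphism~\eqref{E:standard}. We have no bounds for either.

\begin{problem}
Describe one of the families in~$S^4$ by diagrams. Can all components be taken to be spheres or tori?
\end{problem}

\subsection{Other fundamental groups}
Simple connectivity of~$X$ enters in the choice of the blocks in Proposition~\ref{T:tower} and whenever we move circles into a connected summand. The substitution in Lemma~\ref{T:substitution} only needs the curve dual to the fold vanishing cycle to be null-homotopic, which suggests the following.

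\begin{problem}
Does every closed, oriented 4-manifold contain infinitely many pairwise exotic closed orientable surfaces?
\end{problem}

\end{document}
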